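# One Extra Color: A Dynamic Vizing Theorem and the Price of Caching in Matchings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain a $(\Delta+1)$-edge-coloring of a fully dynamic graph with $\mathrm{poly}(\Delta)$ expected amortized update time and recourse, independent of the number of vertices $n$. With $\Delta+h$ colors the bound is $\mathrm{poly}(\Delta/h)$. We also prove that every randomized algorithm for Caching in Matchings with $k\ge3$ matchings has competitive ratio $\Omega(\sqrt{n/k})$. The previous lower bound was polylogarithmic. Hence, for every fixed $k\ge 3$, the randomized competitive ratio is $n^{\Theta(1)}$, and a single extra matching makes it $O(1)$.

## 1. Introduction

All graphs are simple and all adversaries are oblivious.

### Dynamic edge coloring

A graph starts empty and undergoes edge insertions and deletions. Its maximum degree never exceeds a known bound $\Delta$. We must maintain a proper edge coloring with $\Delta+h$ colors. The *recourse* is the number of color changes.

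Kaplan, Naori and Sadeh [KNS26] ask for which $h$ the recourse can be independent of $n$. The best previous results are as follows.

- For $h=1$, the recourse is $O(\Delta^7\log n)$ by Christiansen [Chr23]. It is $O((\Delta/h)^4\log n)$ by the method of Bernshteyn and Dhawan [BD24]; see [SK26]. Extending a *given* coloring by one edge can require $\Omega(\log n)$ changes [CHLPU18].
- Ghaffari and Peng [GP26], improving on [BCPS24], obtain $\mathrm{poly}(\Delta/h)$ expected time for each update. They need $h\ge\sqrt\Delta\,\mathrm{polylog}\,\Delta$.
- On forests, recourse independent of $n$ is possible for $h\ge1$ and impossible for $h=0$ [KNS26].

We show that, in the amortized sense, one extra color suffices on all graphs.

**Theorem 1.** Let $1\le h\le\Delta$ and $\kappa=1+\Delta/h$. A randomized algorithm always maintains a proper $(\Delta+h)$-edge-coloring, and on any sequence of $N$ updates its expected total time and recourse are $O(N\kappa^{10}\log\kappa)$.

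Thus Vizing's bound can be maintained in constant amortized time on bounded-degree graphs. Likewise, $(1+\epsilon)\Delta$ colors can be maintained in $\mathrm{poly}(1/\epsilon)$ amortized time for every $\Delta\ge1/\epsilon$.

### Caching in Matchings

In this problem of Sadeh and Kaplan [SK24], requests are edges of $K_{n,n}$ and the cache consists of $k$ matchings. Each requested edge must be placed in one of them. Inserting an edge into a matching costs 1, and evictions are free.

For randomized algorithms, [SK24] proves an upper bound of $O(n\log k)$ on the competitive ratio. Their lower bound ranges between $\Omega(\log n)$ and $\Omega(\log^2 n)$, depending on $k$. They leave open whether a polylogarithmic ratio is possible. It is not.

**Theorem 2.** For $3\le k<n$, every randomized algorithm for Caching in Matchings has competitive ratio $\Omega(\sqrt{n/k})$.

They also remove the dependence on $n$ by giving the algorithm $k-1$ extra matchings, and ask how few suffice. The result of [GP26] reduces this number to $\tilde O(\sqrt k)$. For randomized algorithms, the answer is one.

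**Corollary 3.** For $1\le h\le k$, a randomized algorithm with $k+h$ matchings is $O((k/h)^{10}\log^2(2k/h))$-competitive against the optimum with $k$ matchings.

*Proof.* In Connection Caching the cache is any graph of bounded degree. There is a randomized algorithm with degree bound $\Delta\ge k$ that is $O(\log\frac{2\Delta}{\Delta-k+1})$-competitive against the optimum with degree bound $k$ ([CKZ99]; see [SK24, §3.3]). That optimum costs no more than the optimum with $k$ matchings.

Run this algorithm with $\Delta=k+\lfloor h/2\rfloor$. Color its cache by Theorem 1, using $\lceil h/2\rceil$ extra colors and independent randomness. The updates do not depend on the coloring, and there are at most two per fetched edge. ∎

### Ideas and credit

Our algorithm uses multi-step Vizing chains [DHZ19, GrP20, Ber22, Chr23]. Its random fans, random truncation and backtracking follow Bernshteyn and Dhawan [BD23, BD24]. Their static algorithms avoid a $\log n$ factor by choosing a *random* uncolored edge, which a dynamic algorithm cannot do.

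The new point is that a suitably built chain writes its random choices into the coloring. If a two-colored path is cut at a random position, then in the final coloring that path ends exactly there. Long chains therefore add entropy to the coloring. A coloring can hold only a bounded amount of entropy, so long chains are rare over any update sequence. This is a form of entropy compression [Mos09], which [HMRST26, AY26] applied across update sequences for other procedures.

The lower bound hides a random codeword of an expander code [SS96] in an edge coloring and reveals it one bit at a time. It uses a version of the roads of [SK24], and gadgets in the style of hardness proofs for precoloring extension [Fia03].

## 2. The coloring algorithm

Let $q=\Delta+h$, so that $\kappa=q/h\ge2$. Put
$$K=\lceil16\kappa\rceil,\qquad A=3K^2\kappa^3,\qquad D=2K^2\kappa^4,\qquad \ell=\lceil128A^2\rceil=O(\kappa^{10}).$$

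On a deletion we just remove the edge. Now suppose an edge $e$ is inserted. Let $G$ be the new graph and $\varphi$ the current coloring of $G-e$.

Let $M(w)$ be the set of colors missing at $w$ in $\varphi$, and let $m(w)=q-\deg_G(w)$. Then $h\le m(w)\le |M(w)|\le q$.

We first search for a chain without changing any color. **All colors in the search refer to $\varphi$.**

### Pieces

A *site* is a tuple $(u,v,\alpha,\beta)$. The *root site* has $uv=e$, oriented by a fixed rule, and its $\alpha,\beta$ are dummy symbols that are not colors. At every other site, $\varphi(uv)=\beta$, and both $u$ and $v$ have an edge of color $\alpha$.

A random *piece* at a site is drawn in two stages.

**The fan.** Set $y_0=u$. For $s=0,\dots,K-1$, draw $c_s$ uniformly from $M(y_s)$ and apply the first case that fits.

1. If $c_s\in M(v)\cup\{\beta\}$, stop. The piece is *direct*. Set $r=s$, $z=y_r$ and $\gamma=c_s$. The piece has no path.
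2. If $c_s\in M(y_i)$ for some $i<s$, take the least such $i$, set $\delta=c_s$, and go to the path stage.
3. Otherwise, let $y_{s+1}$ be the neighbor of $v$ with $\varphi(vy_{s+1})=c_s$.

If case 3 occurs $K$ times, the piece *fails*.

**The path.** If $\delta=\alpha$, set $\gamma=\beta$ and call the piece *special*. Otherwise draw $\gamma$ uniformly from $M(v)$ and call it *ordinary*.

For a vertex $y$ missing $\delta$, let $P(y)$ be the maximal $\gamma\delta$-alternating path from $y$, cut off after $\ell+2$ edges. It may have no edges. Set $r=i$ if $v\notin P(y_i)$, and $r=s$ otherwise. Put $z=y_r$ and $P=P(z)$.

For a piece $B$, let $F(B)$ consist of $v$ and all the *leaves* $y_a$ at which a color was drawn. Let $V(B)$ consist of $F(B)$ and the vertices of $P$. Then $|F(B)|\le K+1$ and $|V(B)|\le2\ell$.

A piece is *long* if its path $P=p_0p_1\cdots$ has $\ell+2$ edges. A long piece offers $\ell$ sites:
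$$\big(p_J,\;p_{J+1},\;\varphi(p_{J-1}p_J),\;\varphi(p_Jp_{J+1})\big),\qquad 1\le J\le\ell .$$
The center $v$ of the next fan is thus the *far* end of the edge at which the path is cut.

We record four facts.

- **(P1)** The leaves are distinct, because the colors used in case 3 are distinct and differ from $\beta$.
- **(P2)** In an ordinary or special piece, each $a<s$ has $c_a\ne\gamma$, and $c_a=\delta$ only if $a=i$.
- **(P3)** In an ordinary piece, $\{\gamma,\delta\}\cap\{\alpha,\beta\}=\emptyset$.
- **(P4)** A piece fails with probability at most $1/16$.

Facts (P2) and (P3) follow directly from the case rules. For (P4), case 3 requires $c_s\in N_s:=M(y_s)\setminus\bigcup_{a<s}M(y_a)$, which has conditional probability at most $|N_s|/h$. The sets $N_s$ are disjoint, so case 3 occurs at most $q/h=\kappa$ times in expectation. Now apply Markov's inequality.

### Chains and the search

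A *chain* is a sequence $B_1,\dots,B_t$ of non-failed pieces such that $B_1$ is at the root site, each $B_{j+1}$ is at a site offered by $B_j$, and
$$V(B_{j+1})\cap F(B_j)=\emptyset,\qquad V(B_{j'})\cap V(B_j)=\emptyset\quad(j'\ge j+2).\tag{S}$$
The chain is *complete* if $B_t$ is not long.

The search keeps a chain on a stack, initially empty. One *iteration* draws a piece $B$ at a uniformly random site offered by the top piece, or at the root site if the stack is empty. It then applies the first rule that fits.

- If $B$ fails, or $V(B)$ meets the set $F$ of the top piece, discard $B$.
- If $V(B)$ meets $V(B_j)$ for some $B_j$ below the top, take the least such $j$. Discard $B$ and pop everything above $B_j$.
- Otherwise push $B$. If $B$ is not long, stop and output the stack.

### Executing a complete chain

Process the pieces in order. For each piece do the following.

1. *Rotate:* give $vy_a$ the color $c_a$ for all $a<r$, and leave $vz$ uncolored.
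2. *Swap:* if the next piece is at the edge $p_Jp_{J+1}$, uncolor that edge and exchange $\gamma$ and $\delta$ on $p_0\cdots p_J$. For the last piece, exchange them on all of $P$, if it has a path.
3. Give $vz$ the color $\gamma$.

## 3. Proof of Theorem 1

### The result is proper and records the chain

**Lemma 4.** Executing a complete chain gives a proper coloring $\psi$ of $G$. Every piece of the chain satisfies the following.

(a) $\psi(vz)=\gamma$, and for $1\le a\le r$ the color $\psi(vy_{a-1})$ is missing at $y_a$ in $\psi$.

(b) Suppose the piece is not direct. Start at $v$, traverse $vz$, and follow the colors $\delta,\gamma,\delta,\dots$ in $\psi$ as long as possible. The resulting path is exactly $v$ followed by the swapped segment.

*Proof.* We show by induction that just before a piece $B$ is executed, the coloring is proper and only its site edge $uv$ is uncolored.

If $B$ has a predecessor, let $T$ be the part of the predecessor's path from its start $z^-$ to $v$. Otherwise let $T$ be empty. By (S), $z^-\notin V(B)$, and the only edges incident with $V(B)$ that have changed so far are those of $T$. The edge $uv$ lost the color $\beta$, and the rest of $T$ had $\alpha$ and $\beta$ exchanged.

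Every vertex of $T$ other than $z^-$ has both $\alpha$ and $\beta$ in $\varphi$. Therefore:

- for $w\in V(B)$, all colors of $M(w)$ are still missing at $w$;
- $\gamma$ is missing at $v$;
- the edges at $v$ other than $uv$ still have their $\varphi$-colors.

Hence the rotation is proper, and a direct piece completes the coloring.

Now let $B$ be ordinary or special. We claim that *$v\notin P$, and after the rotation the $\gamma$-edges and $\delta$-edges at vertices of $P$ are as in $\varphi$.*

If $r=i$, then $v\notin P$ by definition. Suppose $r=s$, and let $Q$ be the $\gamma\delta$-component of $v$ in $\varphi$. It contains $y_i$, which misses $\delta$, so $Q$ is a path with $y_i$ as one end. Its other end is $v$ if $B$ is ordinary, and $z^-$ if $B$ is special. The vertex $y_s$ misses $\delta$ and is neither of these ends. So $y_s\notin Q$, and $P$ is disjoint from $Q$.

By (P2), the rotation moves a color of $\{\gamma,\delta\}$ only if $r=s$ and $c_i=\delta$. In that case it moves $\delta$ from $vy_{i+1}$ to $vy_i$. All three vertices lie in $Q$, hence not on $P$.

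The earlier changes on $T$ are irrelevant for an ordinary piece, by (P3). For a special piece, $P$ starts at an end of an $\alpha\beta$-component of $\varphi$ and avoids both ends of $T$, so it avoids $T$. This proves the claim.

By the claim, step 2 swaps a whole $\gamma\delta$-component that starts at $z$ and avoids $v$. Afterwards $\gamma$ is missing at both $z$ and $v$, so step 3 is proper. This completes the induction.

*Part (a).* After the rotation, $vy_{a-1}$ has color $c_{a-1}\ne\gamma$, which is missing at $y_a$. The swap could spoil this only if $c_{a-1}=\delta$, but then $y_a\in Q$ is not on $P$. By (S), no later piece changes an edge incident with $F(B)$.

*Part (b).* The statement holds just after the piece is executed. We check that it survives for the predecessor of a piece $B$. The path in question has colors $\alpha,\beta$, and consists of the predecessor's center $v^-$ followed by $T-v$.

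By (S), the pieces after $B$ avoid this path, and $B$ avoids $v^-$ and $z^-$. It remains to show that $B$ neither creates nor alters an edge of color $\alpha$ or $\beta$ at an interior vertex $w$ of $T$.

Step 2 does not, since it uses other colors or avoids $T$. Suppose step 1 or 3 changes $vw$. That edge was uncolored or had a color outside $\{\alpha,\beta\}$, because both such edges at $w$ belong to $T$. Its new color lies in $M(w)$ or is the color $\gamma$ of an ordinary piece. (In a special piece $z$ misses $\alpha$, so $z\ne w$.) Neither can be $\alpha$ or $\beta$. ∎

### Pieces spread out

**Lemma 5.** Fix $\varphi$ and a long piece $B^0$. Draw $B^1,B^2,\dots$, each at a uniform site offered by the previous one. Ignore (S), and stop after the first piece that is not long. For every vertex $w$ and every $\rho\ge1$,
$$\Pr[B^\rho\text{ exists and }w\in V(B^\rho)]\le(A/\ell)^\rho .$$

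*Proof.* Fix $\rho\ge0$. For an unordered pair of colors $\Gamma$, let
$$\mu_\Gamma=\max_w\Pr[B^\rho\text{ has a path with color pair }\Gamma\text{ that contains }w],\qquad \mu=\sum_\Gamma\mu_\Gamma .$$
Define $\mu'_\Gamma$ and $\mu'$ likewise for $B^{\rho+1}$. For $\rho=0$ we have $\mu=1$.

The probability that the site of $B^{\rho+1}$ has colors $\Gamma$ and a prescribed vertex $v$ is at most $\mu_\Gamma/\ell$. The same holds for a prescribed $u$. Given the site, a prescribed color occurs among the draws $c_a$ with probability at most $K/h$. Two distinct prescribed colors both occur with probability at most $K^2/h^2$.

A vertex $x\ne u$ is a leaf only if $v$ is one of its at most $\Delta$ neighbors and $\varphi(vx)$ is drawn. Hence
$$\Pr[x\in F(B^{\rho+1})]\le(2+K\kappa)\,\mu/\ell.\tag{1}$$

Now prescribe a triple $(z,\gamma,\delta)$ with $\delta\in M(z)$, and let $\Gamma=\{\gamma,\delta\}$. No edge at $z$ has color $\delta$. Separating the cases $z=u$ and $z\neq u$, the probability that $B^{\rho+1}$ is ordinary with this triple is at most
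$$\frac\mu\ell\Big(\frac Kh+\frac{\Delta K^2}{h^2}\Big)\frac1h\le\frac{2K^2\kappa}{h^2}\cdot\frac\mu\ell .$$
If $B^{\rho+1}$ is special with this triple, then its site has colors $\Gamma$ and $z\ne u$. This has probability at most $K\kappa\mu_\Gamma/\ell$.

Given $w$ and $\Gamma$, at most two triples produce a path through $w$, because $z$ must be an end of the $\Gamma$-component of $w$. Summing over at most $q^2/2$ pairs $\Gamma$ gives
$$\mu'\le(2K^2\kappa^3+2K\kappa)\,\mu/\ell.\tag{2}$$
By (1) and (2), both $\mu'$ and $\Pr[w\in V(B^{\rho+1})]$ are at most $A\mu/\ell$. The lemma follows by induction. ∎

### Backtracking is cheap

For a chain $C$, let $p_\varphi(C)$ be the product of the probabilities of all random choices in its pieces. This includes a factor $1/\ell$ for each non-root site. Let $I$ be the number of iterations of the search.

**Lemma 6.** The search stops with probability 1. For every complete chain $C$ with $t$ pieces,
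$$\mathbb E_\varphi\big[2^I\,\mathbf 1\{\text{the output is }C\}\big]\le4^t\,p_\varphi(C).$$

*Proof.* The *weight* of a sequence of $j$ iterations is $2^j$ times its probability. A *loop* at a stack $S$ is a possibly empty sequence of iterations that starts and ends at $S$ and never pops a piece of $S$.

We claim that the loops at any stack have total weight at most 2. By (S) there are finitely many stacks, so we may assume the claim for all proper extensions of $S$.

Let $\lambda_\rho$ be the total probability of the sequences $B^1,\dots,B^\rho$ in which the first $\rho-1$ pieces are pushed on $S$ and the last returns the stack to $S$. By (P4) and Lemma 5,
$$\lambda_1\le\tfrac1{16}+(K+1)A/\ell\le\tfrac18 .$$
For $\rho\ge2$, the piece $B^\rho$ must meet the top piece of $S$, so $\lambda_\rho\le2\ell(A/\ell)^\rho$. If $S$ is empty, these terms vanish.

Call a nonempty loop *primitive* if it visits $S$ only at its two ends. Its last iteration starts from some stack $S,B^1,\dots,B^{\rho-1}$. Cut the loop at the last push of each of these $\rho-1$ pieces. It splits into $\rho-1$ pushes, each followed by a loop at a larger stack, and one final iteration. So the primitive loops have total weight at most
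$$\sum_{\rho\ge1}2^\rho\,2^{\rho-1}\lambda_\rho\le\frac14+\ell\sum_{\rho\ge2}(4A/\ell)^\rho\le\frac14+\frac{32A^2}{\ell}\le\frac12 .$$
Every loop is a concatenation of primitive loops, and the claim follows.

In the same way, a run with output $C$ splits into $t$ pushes, each preceded by a loop. Such runs have total weight at most $2^t2^tp_\varphi(C)$.

Finally, the partial runs ending at any given stack also have finite total weight. Hence $\sum_j2^j\Pr[I>j]<\infty$, and the search stops almost surely. ∎

### Long chains add entropy

The next lemma fixes the *new* coloring and sums over all old ones.

**Lemma 7.** Fix $G$, $e$, a proper coloring $\psi$ of $G$, and $t\ge1$. Sum over all pairs $(\varphi,C)$ in which $C$ is a complete chain for $\varphi$ with $t$ pieces whose execution gives $\psi$. Then
$$\sum p_\varphi(C)\le\frac Dq\Big(\frac D\ell\Big)^{t-1}.$$

*Proof.* The *trace* of a piece consists of its site, the sequence $y_0,\dots,y_r$, and the colors $\gamma,\delta$. For a direct piece we set $\delta=\text{none}$.

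The coloring $\psi$ and the $t$ traces determine $\varphi$. Indeed, Lemma 4(b) identifies every swapped segment, and each non-root site records the former color of its edge. So the pieces can be undone from last to first.

Given $\varphi$ and the site, a prescribed trace has probability at most
$$\omega\prod_{a=0}^{r-1}\frac1{m(y_a)},\qquad 
\omega=\begin{cases}1/h&\text{if }\delta=\text{none},\\ K/h&\text{if }\delta=\alpha,\\ K/h^2&\text{otherwise.}\end{cases}\tag{3}$$
This is because the draws $c_0,\dots,c_{r-1}$ are prescribed. A direct piece then needs $c_r=\gamma$. Any other piece needs one of the remaining draws to equal $\delta$, and an ordinary piece must also draw $\gamma$.

The bound (3) does not depend on $\varphi$. It therefore suffices to sum the products of these bounds, with a factor $1/\ell$ per non-root site, over all trace sequences consistent with $\psi$.

Fix a site, so that $v$ and $y_0$ are known, and fix $r\ge1$. There are at most $\Delta$ choices for $y_r$. By Lemma 4(a), given $y_a$ there are at most $m(y_a)$ choices for $y_{a-1}$. Choosing $y_r,\dots,y_1$ in this order gives
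$$\sum_{y_1,\dots,y_r}\ \prod_{a=2}^{r}\frac1{m(y_a)}\le\Delta .$$
The product in (3) equals this product times $m(y_r)/(m(y_0)m(y_1))$, a factor of at most $q/h^2$. So each $r\geq1$ contributes at most $\kappa^2$, and $r=0$ contributes 1. The total over $0\le r<K$ is at most $K\kappa^2$.

The color $\gamma=\psi(vy_r)$ is now determined. The sum of $\omega$ over $\delta$ is at most $1/h+K/h+qK/h^2\le2K\kappa/h$. Thus, for a fixed site, the bounds (3) sum to at most $2K^2\kappa^3/h=D/q$.

The first site is fixed. For each later site, Lemma 4(b) determines $u,\alpha,\beta$ from $\psi$ and the previous trace. Only $v$ remains to be chosen, in at most $q$ ways. So each later piece contributes a factor of at most $q\cdot\frac1\ell\cdot\frac Dq=\frac D\ell$. ∎

### Summing over the updates

Since $\ell\ge8D$, Lemmas 6 and 7 give, for every $\psi$,
$$\sum_\varphi\mathbb E_\varphi\big[2^I\mathbf 1\{\text{the new coloring is }\psi\}\big]\le\sum_{t\ge1}4^t\,\frac Dq\Big(\frac D\ell\Big)^{t-1}\le\frac{8D}q.\tag{4}$$

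Fix the update sequence. At any time, let $I_{\rm tot}$ be the number of iterations so far, and put
$$W(\psi)=\mathbb E\big[2^{I_{\rm tot}}\mathbf 1\{\text{the current coloring is }\psi\}\big].$$
Initially $\max W=1$. By (4), an insertion multiplies $\max W$ by at most $8D/q$. A deletion multiplies it by at most $q$, because each new coloring has at most $q$ preimages.

After $N$ updates, if the graph has edge set $E$, we therefore have $\max W\le(8D)^Nq^{-|E|}$. There are at most $q^{|E|}$ colorings, so
$$\mathbb E\big[2^{I_{\rm tot}}\big]\le(8D)^N .$$
By Jensen's inequality, $\mathbb E[I_{\rm tot}]\le N\log_2(8D)=O(N\log\kappa)$. The recourse is at most $2\ell I_{\rm tot}$.

For the running time, store the edges in hash tables keyed by their endpoints and by (vertex, color). Sample a missing color by rejection, using at most $\kappa$ trials in expectation. A further table maps each vertex to the at most two stack pieces containing it. One iteration then takes $O(K^2+\ell)=O(\ell)$ expected time, where popping or executing a piece is charged to its push. This proves Theorem 1. ∎

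## 4. Proof of Theorem 2

Notation is reset in this section. We view the $k$ matchings as colors $0,\dots,k-1$. All implied constants are absolute. We may assume that $n/k$ is large, and we use an even parameter $d=\Theta(\sqrt{n/k})$.

### The code

We use the standard existence of unique-neighbor expanders; see [SS96]. There is a constant $\eta>0$ such that, for all large even $d$, some binary $(d/2)\times d$ matrix $H$ has these properties:

- every row and column has $O(1)$ ones;
- for every set $Y$ of at most $\eta d$ columns, at least $|Y|$ rows have exactly one 1 in $Y$.

Let $X$ be uniform in the kernel of $H$ over $\mathbb F_2$. The kernel has dimension at least $d/2$. After renumbering the coordinates, $X_1,\dots,X_{d/2}$ are therefore independent uniform bits.

**Lemma 8.** Let $R$ be a set of at most $\eta d/2$ rows. Call a vector *light* if it has weight at most $\eta d/2$ and satisfies every parity check outside $R$. The union $U$ of the supports of all light vectors has size at most $|R|$.

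*Proof.* Let $Y$ be any union of such supports. A row with exactly one 1 in $Y$ is violated by one of the corresponding vectors, so it lies in $R$. Hence $|Y|\le\eta d$ implies $|Y|\le|R|$.

Now add the supports one at a time. Each step gives a set of size at most $|R|+\eta d/2\le\eta d$, and hence of size at most $|R|$. ∎

### Encoding the code with lists

Suppose each vertex of a graph has a list of colors. An edge coloring *respects* a vertex if all edges at that vertex have colors from its list.

**Lemma 9.** There is a bipartite graph $T$ on $O(d)$ vertices, with lists $L(v)\subseteq\{0,1,2\}$ satisfying $\deg v\le|L(v)|$, and with *output edges* $f_1,\dots,f_d$, such that:

1. Each $f_i$ joins a leaf $o_i$ with list $\{0,1,2\}$ to a vertex $o_i'$ with list $\{0,1\}$. These $2d$ vertices are distinct.
2. For each codeword $x$, some proper edge coloring respects all vertices and gives every $f_i$ the color $x_i$.
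3. Each row of $H$ has an associated set of vertices. In any proper edge coloring that respects this set, the output edges of the row have colors in $\{0,1\}$ with even sum. Each vertex lies in at most $C=O(1)$ of these sets.

*Proof.* We first express the parity checks by integer equations $x=y+z$ in $0/1$ variables. The relation $a\oplus b=c$ holds exactly when
$$a=g+r,\qquad b=g'+r,\qquad c=g+g'$$
has a $0/1$ solution $g,g',r$. A check on $x_1,\dots,x_j$ holds exactly when the relations $s_a=s_{a-1}\oplus x_a$, with $s_j$ identified with $s_0$, have a solution. Use new auxiliary variables for each check. There are $O(d)$ equations, and every variable occurs $O(1)$ times.

For $i\in\mathbb Z_3$, an edge of *type* $i$ may use only the colors $i$ and $i+1$. Its *bit* is 0 in the first case and 1 in the second. Three edges of different types at a common vertex are properly colored exactly when their bits agree.

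*Variables.* For each variable take a cycle $w_0w_1\cdots$ whose length is a large constant divisible by 6. Give $w_jw_{j+1}$ type $j$, and attach to $w_j$ a *port* edge of type $j+1$. In a proper coloring all these edges carry one common bit, which is the value of the variable. Ports of every type are available from both sides of the bipartition. Unused ports end at new leaves.

*Equations.* For $x=y+z$, take two vertices $p,p'$ joined by an edge that may use any of $0,1,2$.

- Attach to $p$ a type-0 port of $x$ and a type-2 port of $y$.
- Attach to $p'$ a type-0 port of $z$ and a pendant edge of type 1.

Choose the ports so that the graph stays bipartite. Color 0 occurs exactly once at each of $p$ and $p'$. At $p'$ this says that $pp'$ has color 0 exactly when $z=1$. At $p$ it then says $(1-x)+y+z=1$, as required.

Conversely, for $(y,z)=(0,0),(1,0),(0,1)$, color $pp'$ with $1,2,0$ respectively, and color the pendant edge with $2,1,2$.

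Finally, subdivide each edge of type $i$ twice, and give both new vertices the list $\{i,i+1\}$. The two outer edges must then have the same color from this list. All other vertices get the list $\{0,1,2\}$. Let $f_i$ be the last edge of an unused type-0 port of $x_i$. The set associated with a row consists of the gadgets of its equations and of all their variables. ∎

### Enforcing the lists

A *brick* is $K_{k,k}$ minus one edge. Its two vertices of degree $k-1$ are its *ends*. In a proper $k$-edge-coloring both ends miss the same color: a color missing at one end is used exactly $k-1$ times, so it is missing at the other end too.

A *road* is a sequence of $d$ bricks, with an edge from the right end of each brick to the left end of the next. All its bricks miss the same color, the *color of the road*. A road has one free end on each side of the bipartition, and an edge attached there must have the road's color. Changing this color requires changing an edge in every brick.

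Each road below has a *label* in $\{0,1,2\}$, its intended color.

For every vertex $v$ of $T$, add a copy of $K_{k,k-1}$. Call the $k$ vertices of degree $k-1$ its *terminals*, and place them on the side opposite $v$. Join $k-|L(v)|$ terminals to $v$. Join each remaining terminal by a *pin edge* to an end of a new road, using one road for each label in $L(v)$.

Inside $K_{k,k-1}$, each color is missing at exactly one terminal. So the $k$ edges leaving the terminals have distinct colors. This gives:

> $(*)$ If the roads of $v$ are colored by their labels, then the coloring of $T$ respects $v$.

For each $t\le d/2$, also add two unattached *query roads*, labeled 0 and 1. Call the resulting graph $G_0$. We use two more kinds of graph.

- For $1\le t\le d/2$, the graph $G_t$ is $G_0$ plus an edge from $o_t$ to its query road with label $1-X_t$.
- The *calibration graph* $G_*$ consists of all the roads. Those with equal labels are joined end to end, and a new vertex is joined to the free left ends of the three resulting long roads.

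In any proper $k$-edge-coloring of $G_*$, two roads have equal colors exactly when they have equal labels.

All these graphs are simple and share one bipartition. There are $O(d)$ roads and $O(kd^2)$ vertices, so a suitable $d=\Theta(\sqrt{n/k})$ makes them fit in $K_{n,n}$.

### The request sequence

To *present* a graph, request all its edges in a fixed order, and repeat for $d^2$ rounds. A *phase* draws a fresh codeword $X$ and presents
$$G_*,\ G_0,\ G_1,\ \dots,\ G_{d/2}.$$
The input consists of many independent phases.

**Offline cost.** Permanently cache each road, colored by its label. Also permanently cache each copy of $K_{k,k-1}$ with its edges to $v$. Color it so that each pinned terminal misses the label of its road. This is possible by deleting a vertex from a properly colored $K_{k,k}$ and permuting the terminals. These edges have a one-time cost.

In each phase, first fetch the $O(d)$ remaining edges of $G_*$. Then replace them by the $O(d)$ pin edges and edges of $T$, coloring $T$ according to $X$ as in Lemma 9. Each $G_t$ needs one more edge. So a phase costs $O(d)$.

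**Online cost.** Fix the algorithm's random bits and all earlier phases. We show that the phase costs $\Omega(d^2)$ in expectation.

If some round of a presentation costs nothing, then the cache at the start of that round contains the whole presented graph. Call the cache at the start of the first such round the *snapshot* of the presentation. A presentation without a snapshot costs at least $d^2$.

Rename the colors so that every road has its label as its color in the snapshot of $G_*$. Define $Z^t\in\mathbb F_2^d$ by setting $Z^t_i=1$ exactly when $f_i$ has color 1 in the snapshot of $G_t$. If either of these two snapshots does not exist, put $Z^t=0$.

Call an index $t\in\{1,\dots,d/2\}$ *wrong* if $Z^{t-1}_t\ne X_t$. The vector $Z^{t-1}$ depends only on $X_1,\dots,X_{t-1}$. So the number of wrong indices has distribution $\mathrm{Bin}(d/2,1/2)$, and it is at least $d/4$ with probability at least $1/2$.

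It suffices to show that this event forces cost $\Omega(d^2)$. We may assume that all snapshots exist.

Fix a constant $\varepsilon>0$ with $C\varepsilon\le\eta/2$ and $(C+1)\varepsilon\le1/8$. Call a road *bad* if its color differs from its label in some snapshot of the phase. Each bad road costs at least $d$, and the roads are disjoint. If there are at least $\varepsilon d$ bad roads, the cost is at least $\varepsilon d^2$.

Suppose there are fewer. Let $R$ be the set of rows whose associated set contains a vertex with a bad road. Then $|R|\le C\varepsilon d$. By $(*)$ and Lemma 9, every $Z^t$ satisfies all checks outside $R$. Let $U$ be as in Lemma 8.

Discard each wrong index $t$ for which $t\in U$, or a query road of $t$ is bad, or a road of $o_t'$ is bad. At most $(C+1)\varepsilon d\le d/8$ indices are discarded, so at least $d/8$ remain.

Consider a remaining index $t$. In the snapshot of $G_t$, the edge $f_t$ has a color in $\{0,1\}$ and is adjacent to an edge of color $1-X_t$. Hence $Z^t_t=X_t\ne Z^{t-1}_t$.

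The vector $Z^t+Z^{t-1}$ therefore satisfies all checks outside $R$ and has a 1 in a coordinate outside $U$. It cannot be light, so its weight exceeds $\eta d/2$. The algorithm thus pays more than $\eta d/2$ between these two snapshots.

These time intervals are disjoint, so the phase costs at least $\eta d^2/16$.

In all cases, the expected online cost per phase is $\Omega(d^2)$, against $O(d)$ offline. Average over the algorithm's random bits, and let the number of phases grow to absorb the one-time cost and any additive term. The competitive ratio is $\Omega(d)=\Omega(\sqrt{n/k})$. ∎

## 5. What remains open

For fixed $k\ge3$ and no extra matching, the randomized competitive ratio now lies between $\Omega(\sqrt n)$ and $O(n)$. We do not determine the exponent, and our lower bound does not cover $k=2$.

Theorem 1 is amortized, whereas [GP26] bounds the expected cost of each update in its range of palettes. We have not optimized the exponent 10. We do not know whether the dependence on $\Delta$ can be made polylogarithmic when $h=1$.

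## References

- [AY26] Assadi, Yazdanyar. Fully dynamic algorithms for coloring triangle-free graphs. arXiv:2604.20648.
- [BCPS24] Bhattacharya, Costa, Panski, Solomon. Nibbling at long cycles: dynamic (and static) edge coloring in optimal time. SODA 2024.
- [BD23] Bernshteyn, Dhawan. Fast algorithms for Vizing's theorem on bounded degree graphs. arXiv:2303.05408.
- [BD24] Bernshteyn, Dhawan. A linear-time algorithm for $(1+\epsilon)\Delta$-edge-coloring. arXiv:2407.04887.
- [Ber22] Bernshteyn. A fast distributed algorithm for $(\Delta+1)$-edge-coloring. J. Combin. Theory Ser. B, 2022.
- [CHLPU18] Chang, He, Li, Pettie, Uitto. The complexity of distributed edge coloring with small palettes. SODA 2018.
- [Chr23] Christiansen. The power of multi-step Vizing chains. STOC 2023.
- [CKZ99] Cohen, Kaplan, Zwick. Connection caching. STOC 1999.
- [DHZ19] Duan, He, Zhang. Dynamic edge coloring with improved approximation. SODA 2019.
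- [Fia03] Fiala. NP completeness of the edge precoloring extension problem on bipartite graphs. J. Graph Theory, 2003.
- [GP26] Ghaffari, Peng. Constant-time dynamic edge coloring via dynamic splitting and LLL. arXiv:2611.06611.
- [GrP20] Grebík, Pikhurko. Measurable versions of Vizing's theorem. Adv. Math., 2020.
- [HMRST26] Haeupler, Mitrović, Ramachandran, Sheu, Tarjan. Dynamic construction of the Lovász Local Lemma. arXiv:2604.20836.
- [KNS26] Kaplan, Naori, Sadeh. Dynamic edge coloring of forests. arXiv:2605.09711.
- [Mos09] Moser. A constructive proof of the Lovász Local Lemma. STOC 2009.
- [SK24] Sadeh, Kaplan. Caching connections in matchings. ICALP 2024; arXiv:2310.14058.
- [SK26] Sadeh, Kaplan. Beyond Vizing chains: improved recourse in dynamic edge coloring. arXiv:2602.09497.
- [SS96] Sipser, Spielman. Expander codes. IEEE Trans. Inform. Theory, 1996.
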